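\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}{Question}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\PP}{\mathbb P}
\newcommand{\ddc}{\sqrt{-1}\partial\bar\partial}
\newcommand{\Ric}{\operatorname{Ric}}\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\re}{\operatorname{Re}}
\newcommand{\wh}{\widehat\omega}\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
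\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.2em}
\title[Singularities with prescribed shrinkers]{Finite-Time Singularities
of the K\"ahler--Ricci Flow with Prescribed Shrinkers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that every complete K\"ahler--Ricci shrinker is a singularity
model of the K\"ahler--Ricci flow on a projective manifold of the same
dimension. Nothing is assumed about the curvature or the end of the
shrinker. The convergence holds in a holomorphic gauge, at a polynomial
rate, for an open set of initial metrics. Thus the smooth Type I blow-up
limits of compact K\"ahler--Ricci flows are exactly the shrinkers. As an
application we obtain flows on projective fourfolds whose singularity
model is smooth and has unbounded curvature.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

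In the analytic minimal model program of Song--Tian \cite{ST}, the
finite-time singularities of the K\"ahler--Ricci flow carry out the
contractions of birational geometry, and shrinking solitons describe
these contractions at the parabolic scale. Much is now known about the
passage from a flow to its solitons. This paper concerns the passage in
the other direction.

Let $M$ be a compact K\"ahler manifold and consider
\begin{equation}\label{eq:flow}
 \partial_t\omega(t)=-\Ric(\omega(t)),\qquad \omega(0)=\omega_0,
 \qquad 0\le t<T<\infty .
\end{equation}
A \emph{Type I blow-up limit} at $x\in M$ is a pointed limit of the flows
$\tau^{-1}\omega(T+\tau t)$, $t<0$, based at $x$, along a sequence
$\tau\to0$. A \emph{shrinker} is a connected complete K\"ahler manifold
$(X,\omega)$ with a real function $f$ such that $\nabla f$ is holomorphic
and
\begin{equation}\label{eq:shrinker}
 \Ric(\omega)+\ddc f=\omega .
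\end{equation}
It generates a self-similar flow $\wh(t)$, $t<0$, with $\wh(-1)=\omega$.

Jian--Song--Tian \cite{JST} conjectured Type I bounds for the scalar
curvature and the fibre diameters along \eqref{eq:flow}. Jian--Song proved
them for Fano bundles \cite{JSFano} and then in general \cite{JS1,JS2}.
Every Type I blow-up limit is a possibly singular shrinker
\cite[Theorem~1.3]{JS2}, and is the total space of a polarized Fano
fibration \cite{SZ,HZ}. These results restrict the possible models. They
leave open the converse.

\begin{question}\label{q}
Which shrinkers are Type I blow-up limits of compact K\"ahler--Ricci flows?
\end{question}

A compact shrinker is its own model. The shrinker of
Feldman--Ilmanen--Knopf \cite{FIK} on the blow-up of $\C^2$ was realized by
M\'aximo \cite{Max}. In complex dimension two all shrinkers are known
\cite{BCCD,LW} and all occur \cite{CHM,CCHZ,XZ}. Products $\C^m\times F$,
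with $F$ K\"ahler--Einstein, are the models for Fano bundles with fibre $F$
\cite[Theorem~1.2]{JSFano}. See \cite{CHL} for a finer description of
certain birational singularities. The closest general result is due to
Stolarski \cite{Sto}: every asymptotically conical shrinker is a model for
a closed Riemannian Ricci flow, which need not be K\"ahler. On a conical end
the self-similar flow stays regular up to $t=0$, and one can cut off
there. For a general shrinker the singular set at $t=0$ is noncompact, and
it may be all of $X$.

\subsection{Realization of shrinkers}
Our main theorem answers Question~\ref{q} for all smooth shrinkers.

\begin{theorem}\label{thm:main}
Let $(X,\omega,f)$ be a noncompact shrinker of complex dimension $n$. There
are a projective manifold $M$ of dimension $n$, constants $T,\alpha>0$, and
a nonempty set of K\"ahler metrics in one class on $M$, open in the $C^0$
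topology of potentials, with the following property. The flow
\eqref{eq:flow} from any of these metrics exists on $[0,T)$, and there are
open sets $U_\tau$ exhausting $X$ as $\tau\to0$ and holomorphic open
embeddings $\Psi_\tau:U_\tau\to M$ such that
\begin{equation}\label{eq:main}
 \tau^{-1}\Psi_\tau^*\omega(T+\tau t)=\wh(t)+O(\tau^\alpha)
\end{equation}
in $C^m$ on every compact subset of $X\times(-\infty,0)$, for every $m$.
Moreover, for every point $x$ of one fibre of the contraction defined by
the limiting class, $\Psi_\tau^{-1}(x)$ converges in $X$. Thus $(X,\wh(t))$
is the unique Type I blow-up limit at $x$.
\end{theorem}

If $X$ is not flat, \eqref{eq:main} shows that $T$ is the first singular
time. Together with \cite[Theorem~1.3]{JS2} we obtain a characterization.

\begin{corollary}
The smooth Type I blow-up limits of K\"ahler--Ricci flows on compact
K\"ahler manifolds of dimension $n$ are exactly the self-similar flows of
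the $n$-dimensional shrinkers. All of them occur on projective manifolds.
\end{corollary}

\subsection{The curvature of smooth singularity models}
On a Fano bundle with K\"ahler--Einstein fibre, smoothness of the model is
what gives the Type I bound for the full curvature tensor \cite{JSFano}.
Shrinkers have bounded scalar curvature \cite{LZ}, and in complex
dimension two they have bounded curvature \cite{MW,LW}; see \cite{LOQW} for
the question in higher dimensions. Already in complex dimension four,
Theorem~\ref{thm:main} applies to shrinkers for which this fails. For
$a\in\C$ with $a\ne0$ and $a^4\ne1$, put
\begin{equation}\label{eq:Xa}
\begin{gathered}
 q(x)=(x_0^2+x_2^2+2ax_1x_3,\ x_1^2+x_3^2+2ax_0x_2),\qquad x\in\C^4,\\
 X^a=\{([x:w],y)\in\PP^4\times\C^2:\ q(x)=w^2y\}.
\end{gathered}
\end{equation}
This is a smooth fourfold fibred over $\C^2$ in quartic del Pezzo surfaces.

\begin{theorem}\label{thm:example}
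The manifold $X^a$ carries a shrinker with unbounded curvature.
\end{theorem}

Apply Theorem~\ref{thm:main} to $X^a\times\C^{n-4}$.

\begin{corollary}
For every $n\ge4$ there is a K\"ahler--Ricci flow on a projective $n$-fold
whose Type I blow-ups along one fibre converge smoothly to a smooth
shrinker with unbounded curvature. In particular, $(T-t)|\Rm|$ is unbounded
in every neighbourhood of that fibre.
\end{corollary}

\begin{remark}
Theorem~\ref{thm:main} does not treat singular shrinkers, and makes no
claim about initial metrics outside the stated open set. Thus it verifies
the uniqueness in \cite[Conjecture~1.3]{JS2} only for these flows and this
fibre. We do not address the curvature of shrinkers in dimension three.
\end{remark}

The proof of Theorem~\ref{thm:main} has two parts. A Bertini argument
places a neighbourhood of the central fibre of $X$ inside a smooth
projective Fano fibration. This lets the singular set of $\wh$ extend over
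all of $M$, instead of being cut off. We then show that $\wh$ is stable
under $C^0$-small perturbations of its potential near the central fibre.
The only non-decaying modes are pluriharmonic functions and automorphisms,
and barriers pulled back from the base control the flow up to the singular
time without curvature bounds. The improvement-of-flatness scheme is that
of Savin \cite{Savin}; Chiu--Sz\'ekelyhidi \cite{ChiuSz} used it, with the
same two kinds of gauge, for Calabi--Yau cones. The spectral gap goes back
to Futaki \cite{Fut}; compare \cite{EZ}.

For Theorem~\ref{thm:example} we take a limit of solitons on compact Fano
orbifolds; see \cite{WZ} for related existence results. The uniform
estimates adapt Tian's $\alpha$-invariant argument \cite{Tian}, the
continuity method of Tian--Zhu \cite{TZhu}, and the auxiliary
Monge--Amp\`ere equations of Guo--Phong--Tong \cite{GPT}.

Section~\ref{sec:pre} collects notation and basic estimates.
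Sections~\ref{sec:linear} and~\ref{sec:stab} prove the stability of $\wh$,
and Section~\ref{sec:main} proves Theorem~\ref{thm:main}.
Sections~\ref{sec:energy} and~\ref{sec:example} prove
Theorem~\ref{thm:example}.

\section{Preliminaries}\label{sec:pre}

We write $\Delta=g^{i\bar j}\partial_i\partial_{\bar j}$,
$|\partial u|^2=g^{i\bar j}u_iu_{\bar j}$ and $R=\tr_\omega\Ric(\omega)$.
For a real $(1,1)$-form, $|\cdot|$ is the operator norm. Until the end of
Section~\ref{sec:main}, $(X,\omega,f)$ is a fixed noncompact shrinker.

\subsection{The self-similar flow and its scalar equation}
Normalize $f$ by $R+|\partial f|^2=f$. Put
$\xi=g^{i\bar j}f_{\bar j}\partial_i$, $\Theta=e^{-f}\omega^n$ and
$L=\Delta-\re\xi$. Then $\Ric(\Theta)=\omega$ and $Lf=n-f$. We use the
following known facts.
\begin{enumerate}[label=\textup{(S\arabic*)},leftmargin=3em]
\item $R\ge0$, $f$ is proper, and $\int f^k\Theta<\infty$ for all $k$
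\cite{Chen,CZ}.
\item $R$ is bounded \cite{LZ}.
\item $L$ is self-adjoint on $L^2(\Theta)$ with discrete spectrum
\cite{ChZ}.
\item $X$ is a closed subvariety of some $\C^N\times\PP^{N'}$. The torus
generated by $\operatorname{Im}\xi$ acts linearly, and $\xi$ has positive
weights on the coordinates $y_i$ of $\C^N$. The projection
$\pi:X\to\C^N$ has connected fibres, and $-K_X$ is $\pi$-ample
\cite[Section~2.2 and Theorem~3.1]{SZ}.
\end{enumerate}
Fix $p\in(1,2)$ such that $-L$ has no eigenvalue in $(1,p]$.

Let $\delta_\sigma$ be the flow of $\re\xi$ at time $\log\sigma$. Then
$y_i\circ\delta_\sigma=\sigma^{\lambda_i}y_i$ with $\lambda_i>0$. Define
$P$ on $\C^N$ by $\sum|y_i|^2P^{-2\lambda_i}=1$ and $P(0)=0$. Functions on
$\C^N$ are regarded as functions on $X$. Thus $P$ is proper, smooth where
it is positive, and $P\circ\delta_\sigma=\sigma P$. Set
\[
 X_0=\{P=0\},\qquad Q_\sigma=\{P<\sigma\}\times(-\sigma,0).
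\]
The self-similar flow is $\wh(t)=|t|(\delta_{|t|}^{-1})^*\omega$. It
satisfies $\delta_\sigma^*\wh(\sigma t)=\sigma\wh(t)$. Norms on spacetime
refer to $\wh(t)$, and $\Box=\partial_t-\Delta_{\wh(t)}$. Put
\[
 F=|t|\,f\circ\delta_{|t|}^{-1},\qquad
 \Theta_t=(\delta_{|t|}^{-1})^*\Theta=|t|^{-n}e^{-F/|t|}\wh^n,\qquad
 \phi=|t|\log(\Theta/\Theta_t).
\]
Direct computation gives
\begin{gather}
 \partial_tF=-R\circ\delta_{|t|}^{-1},\qquad \Box F=-n,\qquad
 |\partial F|^2\le F,\label{eq:F}\\
 \wh=|t|\omega+\ddc\phi,\qquad
 \dot\phi=\log\frac{\wh^n}{\Theta}+c(t),\qquad c(t)=-n\log|t|-n.
 \label{eq:phi}
\end{gather}
We study smooth solutions of
\begin{equation}\label{eq:MA}
 \dot\psi=\log\frac{(\wh+\ddc\psi)^n}{\wh^n},\qquad \wh+\ddc\psi>0 .
\end{equation}
The equation is preserved by adding a time-independent pluriharmonic
function, and by the rescaling
$\psi\mapsto\sigma^{-1}\psi(\delta_\sigma\,\cdot\,,\sigma t)$.

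\subsection{Basic estimates}

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item There is a continuous function $\rho$ with $C^{-1}P\le\rho\le CP$
and $|F-\rho|\le C|t|$.
\item $\phi(t)\to\rho$ locally uniformly as $t\to0$.
\item For every smooth function $b$ on $\C^N$ and every $A$, the quantity
$|\partial b|^2+|\ddc b|$ is bounded on $\{P\le A\}\times[-A,0)$. Moreover,
\begin{equation}\label{eq:P}
 |\partial P|^2\le CP,\qquad |\ddc P|\le C\qquad\text{where }|t|\le2P .
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:F} and (S2), $F$ converges uniformly as $t\to0$ to some
$\rho\ge0$, with $|F-\rho|\le C|t|$ and $\rho\circ\delta_\sigma=\sigma\rho$.
Since $|f-\rho|\le C$, the function $\rho$ is proper. The orbit of a point
of $\{P=1\}$ is unbounded, so $\rho>0$ on this compact set. On the compact
invariant set $X_0$, homogeneity forces $\rho=0$. This proves (i). Next,
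\[
 \phi=F-|t|f+n|t|\log|t|-|t|\log(\wh^n/\omega^n),
\]
and $|\partial_t\log\wh^n|\le C/|t|$. This proves (ii).

By \eqref{eq:F}, a cutoff $\chi=\chi(F)$ satisfies
$|\partial\chi|^2+|\Box\chi|\le C$. By (i) we may take $\chi=1$ on
$\{P\le A\}\times[-A,0)$, with support in a fixed compact subset of $X$ for
$t\in[-A,0)$. For $y=y_i$ we have $\Box|y|^2=-|\partial y|^2$ and
$\Box|\partial y|^2=-|\nabla\partial y|^2$. Hence
$\chi^2|\partial y|^2+\Lambda|y|^2$ is a subsolution for large $\Lambda$,
and the maximum principle bounds $|\partial y_i|$. The chain rule gives the
bound for $b$. It also gives \eqref{eq:P} on $\{P=1\}$, and the general
case follows by scaling.
\end{proof}

The next lemma controls solutions up to the singular time.

\begin{lemma}\label{lem:barrier}
There are $c_0,C_0>0$ with the following property. Let $r\in\{\frac12,1\}$,
$\sigma\le\frac12$ and $\eps\le c_0$. Suppose $\psi$ solves \eqref{eq:MA}
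on $\{P\le r\}\times[-\sigma,0)$, and $|\psi|\le\eps(P+\sigma)^p$ wherever
$t=-\sigma$ or $P=r$. Then $|\psi|\le C_0\eps\sigma^p$ on $Q_\sigma$.
\end{lemma}
\begin{proof}
Choose a smooth nondecreasing $\beta$ with $\beta=1$ on $[0,\frac12]$ and
$\beta(s)=s$ for $s\ge2$. Then $P_\sigma=\sigma\beta(P/\sigma)$ is smooth
and comparable to $P+\sigma$. For $|t|\le\sigma$, \eqref{eq:P} gives
$|\partial P_\sigma|^2\le CP_\sigma$ and $|\ddc P_\sigma|\le C$. Put
$D=P_\sigma+K(t+\sigma)$ and $B=D^p$. Then
\[
 \partial_tB=pKD^{p-1},\qquad |\ddc B|\le CD^{p-1},
\]
with $C$ independent of $K$. Fix $K$ so that $\partial_tB\ge2n|\ddc B|$.
On $\{P\le1\}$ we have $|\ddc B|\le C_1$. Recall that $\log(1+s)\le s$, and
$\log(1-s)\ge-2s$ for $0\le s\le\frac12$. So for $\eps'\le1/(2C_1)$, the
function $\eps'B$ is a supersolution of \eqref{eq:MA} and $-\eps'B$ is a
subsolution. Since $B$ is comparable to $(P+\sigma)^p$, the comparison
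principle with $\eps'=C\eps$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:savin}
For every compact $K\subset Q_1$ and every $m$ there are $\eps,C>0$ such
that a solution of \eqref{eq:MA} on $Q_1$ with $\sup|\psi|\le\eps$
satisfies $\|\psi\|_{C^m(K)}\le C\sup|\psi|$.
\end{lemma}
\begin{proof}
We use the parabolic form of Savin's theorem \cite[Theorem~1.1]{Wang}. Let
$\mathcal F(D^2u,x,t)$ be continuous and nondecreasing in $D^2u$, with
$\mathcal F(0,x,t)=0$. Suppose it is smooth and uniformly elliptic where
$|D^2u|\le\delta$. Then a solution of $u_t=\mathcal F$ with sufficiently
small sup norm has interior $C^{2,\alpha}$ norm at most $\delta$. The
required smallness depends only on $\mathcal F$ where $|D^2u|\le\delta$.

On a compact coordinate cylinder choose $A\ge1$ with $\dot\psi\ge-A$. Let
$\mathcal F$ be the maximum of $-A$ and the right side of \eqref{eq:MA},
the latter being read as $-\infty$ outside the positive cone. Then $\psi$
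solves $\psi_t=\mathcal F$, and $\mathcal F$ is independent of $A$ near
$D^2u=0$. The theorem and the Schauder estimates bound all derivatives of
$\psi$. Finally, write \eqref{eq:MA} as a linear equation
$\dot\psi=a^{i\bar j}\psi_{i\bar j}$ and apply the Schauder estimates again.
\end{proof}

\section{Linear estimates}\label{sec:linear}

If $Lu=-\lambda u$, then $\hat u=|t|^\lambda u\circ\delta_{|t|}^{-1}$
solves $\Box\hat u=0$. After rescaling, the modes with $\lambda\le1$ do not
decay. We show that they are all gauge transformations.

\subsection{The low eigenfunctions}
Let $\cP$ be the span of the real and imaginary parts of the holomorphic
$L^2$ eigenfunctions of $-L$ with eigenvalue at most $1$. For $h\in\cP$ we
have $\hat h=h$. Let $\cK$ be the space of real $L^2$ eigenfunctions $u$
with eigenvalue $1$ that are invariant under $\operatorname{Im}\xi$ and for
which $g^{i\bar j}u_{\bar j}\partial_i$ is holomorphic.

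\begin{lemma}\label{lem:spec}
Every real eigenfunction of $-L$ with eigenvalue $\lambda\le1$ lies in
$\cP+\cK$.
\end{lemma}
\begin{proof}
The field $\operatorname{Im}\xi$ is Killing and preserves $f$. So it acts
skew-adjointly on the complexified eigenspace, and it suffices to consider
complex eigenfunctions with $(\xi-\bar\xi)u=2\nu u$, $\nu\in\mathbb R$.
After conjugating, $\nu\ge0$. With the adjoint taken in $L^2(\Theta)$,
\[
 \bar\partial^*\bar\partial u=-\Delta u+\bar\xi u=(\lambda-\nu)u .
\]
By \eqref{eq:shrinker} and the Bochner--Kodaira formula,
$\eta=\bar\partial u$ satisfies
$(\nabla^{0,1})^*\nabla^{0,1}\eta=(\lambda-\nu-1)\eta$. Since $\eta\in L^2$
and $X$ is complete, distance cutoffs justify integration by parts:
\[
 \int|\nabla^{0,1}\eta|^2\,\Theta=(\lambda-\nu-1)\int|\eta|^2\,\Theta .
\]
Either $u$ is holomorphic, or $\lambda=1$ and $\nu=0$. In the second case
the same identity holds for the real and imaginary parts of $u$, and shows
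that they lie in $\cK$.
\end{proof}

For $u\in\cK$ put $V_u=\re(g^{i\bar j}u_{\bar j}\partial_i)$. This field
commutes with $\operatorname{Im}\xi$, and hence, being real holomorphic,
with $\re\xi$. So $V_uP/P$ is $\delta_\sigma$-invariant, and
$|V_uP|\le C\|u\|P$. Therefore $V_u$ is complete. Its time-one map $g_u$ is
an automorphism that commutes with all $\delta_\sigma$ and satisfies
\begin{equation}\label{eq:gP}
 e^{-C\|u\|}P\le P\circ g_u\le e^{C\|u\|}P .
\end{equation}
For $g=g_u$ define
\[
 U_g=|t|\log\frac{\Theta_t}{g^*\Theta_t}
 =g^*\phi-\phi+|t|\log\frac{\Theta}{g^*\Theta},\qquad
 g\cdot\psi=g^*\psi+U_g .
\]
By \eqref{eq:phi}, if $\psi$ solves \eqref{eq:MA} then so does
$g\cdot\psi$, and its K\"ahler form is $g^*(\wh+\ddc\psi)$.

\begin{lemma}\label{lem:aut}
For $u\in\cK$ we have $U_{g_{su}}=\int_0^s\hat u\circ g_{ru}\,dr$, and
$|\hat u|\le C\|u\|$ on $Q_1$.
\end{lemma}
\begin{proof}
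The formula follows from $\mathcal L_{V_u}\Theta=(Lu)\Theta=-u\Theta$. Since
$V_u\hat u=|\partial\hat u|^2\ge0$, the function $s\mapsto U_{g_{su}}$ is
convex. Hence $-U_{g_{-u}}\le\hat u\le U_{g_u}$. Both bounds are bounded on
$Q_1$ by Lemma~\ref{lem:basic}(ii), and $\cK$ is finite dimensional.
\end{proof}

\subsection{Expansion of bounded solutions}

\begin{proposition}\label{prop:linear}
If $\Box w=0$ and $|w|\le1$ on $Q_1$, there are $h\in\cP$ and $u\in\cK$
with $\|h\|+\|u\|\le C$ such that
\[
 |w-h-\hat u|\le C(P+|t|)^p\qquad\text{on }
 \{P\le\tfrac12\}\times[-\tfrac12,0).
\]
\end{proposition}
\begin{proof}
We have $\Box w^2=-2|\partial w|^2$ and
$\Box|\partial w|^2=-|\nabla\partial w|^2-|\nabla\bar\partial w|^2$. By
Lemma~\ref{lem:basic}(iii), cutoffs depending on $P$ and $t$ have bounded
gradient and bounded $\Box$. The argument used for $y_i$ therefore bounds
$|\partial w|$ on $Q_{9/10}$.

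Let $\chi=\chi(P)$ equal $1$ for $P\le\frac34$ and $0$ for $P\ge\frac78$.
For $s\ge\log2$ put $t=-e^{-s}$ and
$v(\cdot,s)=(\chi w)(\delta_{|t|}\,\cdot\,,t)$. Then $\partial_sv=Lv+e$,
where $e$ is bounded and supported in $\{P\ge\frac34e^s\}$. By (S1) and
Lemma~\ref{lem:basic}(i), $\int P^4\Theta<\infty$. Hence
$\|e(s)\|_{L^2(\Theta)}\le Ce^{-2s}$.

Expand $v$ in eigenfunctions. The coefficient of an eigenfunction with
eigenvalue $\lambda\le1$ is $c_\lambda e^{-\lambda s}+O(e^{-2s})$, with
$|c_\lambda|\le C$. By Duhamel's formula and the choice of $p$, the
remaining part of $v$ has norm $O(e^{-ps})$. Lemma~\ref{lem:spec} now gives
$h$ and $u$ such that $z=w-h-\hat u$ satisfies
\[
 \|z(\delta_{|t|}\,\cdot\,,t)\|_{L^2(\{P\le A\},\Theta)}\le C_A|t|^p
 \qquad\text{for }|t|\le1/(2A)\text{ and every }A\ge1 .
\]
Also $\Box z=0$, and $|z|\le C$ on $Q_1$ by Lemma~\ref{lem:aut}. Interior
estimates for $\partial_s-L$ on fixed compact sets give
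\begin{equation}\label{eq:inner}
 |z|\le C_A|t|^p\qquad\text{where }P\le A|t|,\ P\le\tfrac12,\
 |t|\le\tfrac12 .
\end{equation}

On the region $\{2K|t|\le P\le\frac12\}$ put $B=(P+Kt)^p$. Here
$P/2\le P+Kt\le P$, so \eqref{eq:P} gives $\Box B\ge0$ for a large fixed
$K$. The parabolic boundary consists of $\{P=\frac12\}$ and
$\{P=2K|t|\}$. On the first part $|z|\le CB$ because $z$ is bounded, and on
the second by \eqref{eq:inner}. The maximum principle gives
$|z|\le CB\le CP^p$ in the region. With \eqref{eq:inner} this proves the
proposition.
\end{proof}

\section{Stability of the self-similar flow}\label{sec:stab}

\begin{proposition}\label{prop:improve}
There are $\kappa\in(0,\frac12)$ and $\eps_0,C>0$ with the following
property. If $\psi$ solves \eqref{eq:MA} on $Q_1$ and
$|\psi|\le\eps\le\eps_0$, there are $h\in\cP$ and $u\in\cK$ with
$\|u\|\le C\eps$ such that
\[
 |g_u\cdot\psi-h|\le\tfrac12\kappa\eps\qquad\text{on }Q_\kappa .
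\]
\end{proposition}
\begin{proof}
Let $C$ be the constant of Proposition~\ref{prop:linear}; we choose
$\kappa$ below. Suppose the assertion fails for solutions $\psi_j$ with
$|\psi_j|\le\eps_j\to0$. By Lemma~\ref{lem:savin}, a subsequence of
$\psi_j/\eps_j$ converges smoothly on compact subsets of $Q_1$ to some $w$
with $\Box w=0$ and $|w|\le1$. Take $h,u$ from
Proposition~\ref{prop:linear} and put
\[
 \psi_j'=g_{-\eps_ju}\cdot\psi_j-\eps_jh .
\]
For large $j$ this solves \eqref{eq:MA} on
$\{P\le\frac12\}\times[-\frac12,0)$, by \eqref{eq:gP}.
Lemma~\ref{lem:aut} gives $|\psi_j'|\le C'\eps_j$ on this whole set, and
$\psi_j'/\eps_j\to w-h-\hat u$ on its compact subsets. In particular the
convergence is uniform on the slice $t=-\kappa$. Hence, for large $j$,
\[
 |\psi_j'|\le C''\eps_j(P+\kappa)^p\qquad\text{where }t=-\kappa
 \text{ or }P=\tfrac12 ,
\]
and $C''$ depends only on the shrinker. Lemma~\ref{lem:barrier} gives
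$|\psi_j'|\le C_0C''\kappa^p\eps_j$ on $Q_\kappa$. If $\kappa$ was chosen
with $C_0C''\kappa^{p-1}\le\frac12$, this is a contradiction.
\end{proof}

\begin{theorem}\label{thm:stab}
There is $\alpha>0$ with the following property. Let $\psi$ solve
\eqref{eq:MA} on $Q_\sigma$ with $|\psi|\le\eps_0\sigma$, and put
$\widetilde\omega=\wh+\ddc\psi$. Then there is an automorphism $g$ of $X$,
commuting with all $\delta_\tau$, such that
\[
 \tau^{-1}(g\circ\delta_\tau)^*\widetilde\omega(\tau t)
 =\wh(t)+O(\tau^\alpha)\qquad(\tau\to0)
\]
in $C^m$ on every compact subset of $X\times(-\infty,0)$, for every $m$.
\end{theorem}
\begin{proof}
By scaling we may take $\sigma=1$. Apply Proposition~\ref{prop:improve},
rescale by $\kappa$, and repeat. We obtain solutions $\psi_k$ on $Q_1$ with
$|\psi_k|\le2^{-k}\eps_0$, and $u_k\in\cK$ with $\|u_k\|\le C2^{-k}$, such
that
\[
 \wh+\ddc\psi_k=\kappa^{-k}(G_k\circ\delta_{\kappa^k})^*
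 \widetilde\omega(\kappa^kt),\qquad G_k=g_{u_1}\circ\dots\circ g_{u_k}.
\]
On compact sets $g_{u_k}^{\pm1}$ is within $O(2^{-k})$ of the identity in
$C^m$. By \eqref{eq:gP}, all partial products map a given compact set into
a fixed compact set. Hence $G_k$ converges to an automorphism $g$, and
$G_k^{-1}g$ is within $O(2^{-k})$ of the identity in $C^m_{\rm loc}$. By
Lemma~\ref{lem:savin},
\[
 \kappa^{-k}(g\circ\delta_{\kappa^k})^*\widetilde\omega(\kappa^kt)
 =(G_k^{-1}g)^*(\wh+\ddc\psi_k)=\wh+O(2^{-k})
\]
on compact subsets of $Q_1$. Given a compact subset of $Q_A$, write
$\tau=\kappa^k\tau'$ with $\kappa/A<\tau'\le1/A$. Rescaling by $\tau'$
carries it into a fixed compact subset of $Q_1$. This proves the theorem
with $\kappa^\alpha=\frac12$.
\end{proof}

\section{Proof of Theorem 1.1}\label{sec:main}

The natural equivariant compactifications of $X$ are in general singular.
We give up the symmetry and pull the fibration back to a projective space.

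\begin{proposition}\label{prop:compact}
There are a projective manifold $M$ of dimension $n$ and a morphism
$\Phi:M\to\PP^N$ such that $-K_M$ is $\Phi$-ample and the following holds.
For some affine coordinates $z$ on $\PP^N$ and some $r>0$, a neighbourhood
of $\Phi^{-1}\{|z|\le2r\}$ is biholomorphic to an open subset of $X$. Under
this identification $X_0=\Phi^{-1}(0)$ and
$\{P\le1\}\subset\Phi^{-1}\{|z|\le r/2\}$.
\end{proposition}
\begin{proof}
By (S4), a rational element of the torus Lie algebra near
$\operatorname{Im}\xi$ gives an algebraic $\C^*$-action on $X$ with
positive integer weights $d_i$ on the $y_i$. Let $s=(s_1,\dots,s_N)$, where
$s_i$ is a homogeneous polynomial of degree $d_i$ on $\C^{N+1}$, and put
\[
 M=\{(Z,x)\in(\C^{N+1}\setminus0)\times X:\ s(Z)=\pi(x)\}/\C^*,\qquad
 \Phi[Z,x]=[Z].
\]
The maps $(s,Z,x)\mapsto s(Z)-\pi(x)$ and $(s,Z)\mapsto s(Z)$ are
submersions to $\C^N$. By Sard's theorem we may choose $s$ so that $0$ is a
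regular value of both $s(Z)-\pi(x)$ and $s(Z)$. The action is free and
proper, so $M$ is smooth of dimension $n$. It is a closed subvariety of the
$\PP^{N'}$-bundle over $\PP^N$ associated with the linear action on
$\PP^{N'}$, and so it is projective.

Over an affine chart, $M$ is cut out of $\C^N\times X$ transversally by $N$
functions. So $K_M$ is there the pullback of $K_X$, and $-K_M$ is
$\Phi$-ample. The $N$ hypersurfaces $\{s_i=0\}$ have a common point, which
we take as the origin of an affine chart. Near it $s$ is a local
biholomorphism. This identifies the part of $M$ over a small ball with a
neighbourhood of $X_0$ in $X$. Compose the identification with
$\delta_\sigma$, for small $\sigma$, to obtain the last inclusion, and
replace $M$ by the component containing $X_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We shift time so that the singular time is $0$.

\emph{Step 1: the equation on $M$.}
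Let $\omega_{FS}=\ddc\log(1+|z|^2)$. Choose a volume form $\Omega$ on $M$
and $k_0>0$ with $\Ric(\Omega)+k_0\Phi^*\omega_{FS}>0$. For $k>k_0$ to be
fixed, put $\theta=k\Phi^*\omega_{FS}$, $\omega_1=\Ric(\Omega)+\theta$ and
\[
 \bar\omega_t=|t|\Ric(\Omega)+\theta=|t|\omega_1+(1-|t|)\theta>0,
 \qquad -1\le t<0 .
\]
By \cite{TZhang}, the flow from any K\"ahler metric
$\bar\omega_{-\sigma}+\ddc\varphi(-\sigma)$ exists on $[-\sigma,0)$. It
equals $\bar\omega_t+\ddc\varphi$, where
\begin{equation}\label{eq:MAM}
 \dot\varphi=\log\frac{(\bar\omega_t+\ddc\varphi)^n}{\Omega}+c(t).
\end{equation}
On $U=\Phi^{-1}\{|z|<2r\}$ put $b=k\log(1+|z|^2)$ and
\[
 \widehat\varphi=\phi-b-|t|\log(\Theta/\Omega).
\]
By \eqref{eq:phi}, $\bar\omega_t+\ddc\widehat\varphi=\wh$, and
$\widehat\varphi$ solves \eqref{eq:MAM}. Hence
$\psi=\varphi-\widehat\varphi$ solves \eqref{eq:MA} on $U$. By
Lemma~\ref{lem:basic}, $\widehat\varphi(t)\to\rho-b$ uniformly on $U$.

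\emph{Step 2: the initial metrics.}
Put $v=(k-k_0)\log\frac{|z|^2}{1+|z|^2}+A$. This function is smooth on
$M\setminus X_0$, and there $\bar\omega_t+\ddc v>0$. We have
\[
 v+b=(k-k_0)\log|z|^2+k_0\log(1+|z|^2)+A .
\]
Since $\rho$ is bounded on $U$, we can fix $k$ and $A$ so that
$v+b\le\rho-2$ for $|z|\le r/2$ and $v+b\ge\rho+2$ for $r\le|z|<2r$.

Let $\widetilde\max$ be a regularized maximum that equals the maximum when
its arguments differ by at least $1$. Define
$\varphi_\sigma=\widetilde\max(\widehat\varphi(-\sigma),v)$ on $U$ and
$\varphi_\sigma=v$ elsewhere. For small $\sigma$ this is a smooth K\"ahler
potential for $\bar\omega_{-\sigma}$, equal to $\widehat\varphi(-\sigma)$
on $\{P\le1\}$. As $\sigma\to0$ it converges uniformly to a continuous
$\theta$-plurisubharmonic function $\varphi_0$, equal to $\rho-b$ on
$\{P\le1\}$. Our open set consists of the K\"ahler potentials with
\[
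 \sup_M|\varphi(-\sigma)-\varphi_\sigma|<\sigma^2 ,
\]
where $T=\sigma$ is small and is fixed below.

\emph{Step 3: the potential moves little.}
We claim that for all these flows
\begin{equation}\label{eq:little}
 \sup_{M\times[-\sigma,0)}|\varphi-\varphi_0|\longrightarrow0\qquad
 (\sigma\to0).
\end{equation}
At a spatial minimum of $\varphi-(1-|t|)\varphi_0$, the
$\theta$-plurisubharmonicity of $\varphi_0$ gives
$\bar\omega_t+\ddc\varphi\ge|t|\omega_1$. So $\dot\varphi\ge-C$ there, and
the minimum decreases by at most $C\sigma$. For the upper bound, fix
$\eta>0$ and a smooth $\varphi'$ with $|\varphi'-\varphi_0|\le\eta$. At a
spatial maximum of $\varphi-\varphi'$ we have
$\dot\varphi\le C_\eta+c(t)$, and $c$ is integrable. Hence
$\varphi\le\varphi_0+2\eta+o(1)$. This proves \eqref{eq:little}.

\emph{Step 4: conclusion.}
By \eqref{eq:little}, $\psi=o(1)$ uniformly on
$\{P\le1\}\times[-\sigma,0)$, while $|\psi|\le\sigma^2$ at $t=-\sigma$.
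Since $p<2$, Lemma~\ref{lem:barrier} applies with $r=1$ and some
$\eps=o(1)$. For a small fixed $\sigma$ it gives $|\psi|\le\eps_0\sigma$ on
$Q_\sigma$. Theorem~\ref{thm:stab} proves \eqref{eq:main} with
$\Psi_\tau=g\circ\delta_\tau$ and $U_\tau=\Psi_\tau^{-1}\{P<1\}$.

Finally, $X_0$ is a fibre of the contraction defined by $[\theta]$. For
$x\in X_0$, the points $\Psi_\tau^{-1}(x)=\delta_\tau^{-1}g^{-1}(x)$ run
along a gradient trajectory of $f$ in the compact set $X_0$. As the
Hamiltonian of a Killing field, $f$ is Morse--Bott, so the trajectory
converges.
\end{proof}

\section{Compact approximations and uniform estimates}\label{sec:energy}

From now on $X=X^a$ and $\pi=y$; the notation of the previous sections is
reset. The curve $E=\{q=0\}\subset\PP^3$ is a smooth elliptic quartic,
since the pencil contains four distinct singular quadrics. Hence $X$ is
smooth, and $\{w\ne0\}\cong\C^4$ is dense in it. Let $G\subset U(4)$ be
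generated by $x_j\mapsto x_{j+1}$ and $x_j\mapsto i^jx_j$. It acts
unitarily on $q$, and so acts on $X$. The commuting $\C^*$-action
$(x,w,y)\mapsto(\lambda x,w,\lambda^2y)$ has generator
$\xi=\sum x_j\partial_j$. \emph{Invariant} means invariant under
$G\times S^1$. Let $dx$ be Lebesgue measure, $B$ the unit ball in $\C^4$,
and $d\sigma$ the uniform probability measure on $S^7$.

\subsection{The orbifolds}
Let $X_k$ be the orbifold quotient of
$(X\times\C)\setminus\{y=0,\zeta=0\}$ by $\C^*$, acting with weight $k$ on
$\zeta\in\C$. It compactifies $X/\mathbb Z_k$, and we identify invariant
objects on $X_k$ with their lifts to $X$. Let $\cH_k$ be the set of
invariant functions $\varphi$ on $\C^4$ such that $e^{-\varphi}dx$ is the
lift of a smooth volume form on $X_k$ with positive Ricci form
$\omega_\varphi=\ddc\varphi$.

Define $N(y,\zeta)$ by $|y|^2N^{-2}+|\zeta|^2N^{-k}=1$. Then $\log N$ is a
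K\"ahler potential on $\PP(2,2,k)$. By adjunction,
$\log(|x|^2+N|w|^2)+(3+k)\log N$ is a positively curved weight on
$-K_{X_k}$. Setting $w=\zeta=1$ gives $\rho_k\in\cH_k$, and every
$\varphi\in\cH_k$ satisfies
\begin{equation}\label{eq:growth}
 \varphi=\log(1+|x|^2)+(3+k)\log(1+|q(x)|)+O(1).
\end{equation}
For $l<k$, $\rho_l-\varphi$ is smooth on $X$ and equals
$-(k-l)\log|y|+O(1)$ at infinity.

The moment map $\mu_\varphi=\xi\varphi$ is smooth on $X_k$, with range
$[0,4+k]$. The function $s\mapsto\varphi(e^{s/2}x)$ is convex with
derivative $\mu_\varphi$. If $q(x)\ne0$, this derivative increases from $0$
to $4+k$. The reduced space at level $\lambda$ is $\PP^3$ with class
$\lambda H$ if $\lambda<1$. For $\lambda>1$ it is the blow-up of $\PP^3$
along $E$, with class $\lambda H-\frac{\lambda-1}2E$. By the
Duistermaat--Heckman theorem, $\mu_\varphi$ pushes $\omega_\varphi^4$ on
$X$ to a fixed multiple of $D(\lambda)d\lambda$ on $[0,4+k]$, where
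$D=\lambda^3$ for $\lambda\le1$ and $D=3\lambda-2$ for $\lambda\ge1$.

Let $b_k$ be the number for which $De^{-b_k\lambda}d\lambda$ has mean $4$
on $[0,4+k]$. We have
$\int_0^\infty De^{-b\lambda}d\lambda=6b^{-2}\int_0^1se^{-bs}ds$, so the
mean on $[0,\infty)$ lies between $2/b$ and $2/b+1$. Hence
$b_k\to b\in(\frac12,\frac23)$. We take $k$ so large that
$b_k\in(\frac12,\frac23)$, and define probability measures on $X$ by
\[
 m_\varphi=V_k^{-1}e^{-b_k\mu_\varphi}\omega_\varphi^4 .
\]
The constants $V_k$ converge to a positive limit. The equation
$m_\varphi=e^{c-\varphi}dx$ implies \eqref{eq:shrinker} with
$f=b_k\mu_\varphi$.

The linearization of $\log m_\varphi$ is $\Delta-b_k\xi$, which is
symmetric and nonpositive on invariant functions with respect to
$m_\varphi$. So there is an increasing concave functional $\cE$ on $\cH_k$
with $\delta\cE=\int\delta\varphi\,dm_\varphi$. Potentials that are
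nonpositive on $B$ are at most $\rho_k+C(k)$, so we may normalize $\cE$ by
\begin{equation}\label{eq:Enorm}
 \sup\{\cE(\varphi):\varphi\in\cH_k,\ \varphi\le0\text{ on }B\}=0 .
\end{equation}
Put
\[
 \cM(\varphi)=\int\log\frac{m_\varphi}{e^{-\varphi}dx}\,dm_\varphi
 -\cE(\varphi),\qquad T_s\varphi(x)=\varphi(e^{s/2}x)-4s .
\]
Since $\int(\mu_\varphi-4)dm_\varphi=0$, the functional $\cM$ is unchanged
by $T_s$. It is also unchanged by adding constants.

\subsection{Uniform coercivity}
The first lemma follows the use of Nadel vanishing in \cite{Nadel,CS}.

\begin{lemma}\label{lem:alpha}
Let $0<\gamma<1$. If $\psi$ is $G$-invariant and plurisubharmonic on
$\C^4$, with $\psi(\lambda x)=\psi(x)+4\log|\lambda|^2$ and
$\int\psi\,d\sigma\ge-A$, then
$\int e^{-\gamma\psi}d\sigma\le C(\gamma,A)$.
\end{lemma}
\begin{proof}
Such functions with mean zero form a compact set in $L^1$. By the
semicontinuity theorem \cite[Theorem~0.2]{DK}, it suffices to show that
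$e^{-\gamma\psi}$ is integrable for each $\psi$ and each $\gamma<1$.
Otherwise its multiplier ideal defines a nonempty proper $G$-invariant
subscheme $V\subset\PP^3$. Nadel vanishing gives
$H^j(\mathcal I_V(m))=0$ for $j>0$ and $m\ge0$. So for $m\ge0$ the value
$h(m)$ of the Hilbert polynomial of $V$ is the dimension of a quotient of
the representation of $G$ on forms of degree $m$. In particular $h(0)=1$.
On this representation the two generators commute up to $i^{\pm m}$. Taking
determinants shows that $h(1),h(2),h(3)$ are even. But $\deg h\le2$, so
$h(0)=3h(1)-3h(2)+h(3)$ is even, a contradiction.
\end{proof}

For $0<\lambda<4+k$ put
$\varphi_\lambda(x)=\inf_s(\varphi(e^{s/2}x)-\lambda s)$. By Kiselman's
minimum principle \cite{Kis} this is plurisubharmonic, and it is
logarithmically homogeneous of degree $\lambda$. Its mean $S(\lambda)$ on
$S^7$ is concave in $\lambda$, and
$\sup_{S^7}\varphi_\lambda\le S(\lambda)+C_*\lambda$ for an absolute
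constant $C_*$. Call $\varphi$ \emph{normalized} if $\varphi\le0$ on $B$
and $S(4)\ge-4C_*$.

Every $\varphi$ becomes normalized after applying some $T_s$ and adding a
constant. Indeed, $T_s$ adds $(\lambda-4)s$ to $S(\lambda)$. So we can
arrange that $S(\lambda)+C_*\lambda$ has maximum $0$, attained at
$\lambda=4$. If $q(x)\ne0$, then $\varphi(x)=\varphi_\lambda(x)$ for
$\lambda=\mu_\varphi(x)$. Hence $\varphi\le0$ on $S^7$, and so on $B$.

Fix a smooth convex $\chi$ with $\chi=0$ on $(-\infty,0]$,
$0\le\chi'\le1$ and $u_+-1\le\chi(u)\le u_+$.

\begin{proposition}\label{prop:coercive}
Let $l\le k$ and $\rho\in\cH_l$. Every normalized $\varphi\in\cH_k$
satisfies $\cE(\varphi)\le0$ and
\begin{align}
 \int(\rho-\varphi)_+\,dm_\varphi&\le-5e^{4+l}\cE(\varphi)+C(\rho),
 \label{eq:energy}\\
 \cM(\varphi)&\ge-\tfrac12\cE(\varphi)-C.\label{eq:coercive}
\end{align}
The constants do not depend on $k$.
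\end{proposition}
\begin{proof}
We may assume $\rho\le0$ on $B$. Put $u=\rho-\varphi$ and
$\varphi^t=\varphi+t\chi(u)$ for $t\in[0,1]$. If $l<k$, then $\chi(u)$ has
compact support in $X$. We have
\[
 \omega_{\varphi^t}\ge(1-t\chi')\omega_\varphi+t\chi'\omega_\rho,\qquad
 \mu_{\varphi^t}\le\mu_\varphi+4+l .
\]
So $\varphi^t\in\cH_k$ and $m_{\varphi^t}\ge(1-t)^4e^{-4-l}m_\varphi$.
Integrating in $t$ gives
$\cE(\varphi^1)-\cE(\varphi)\ge\frac15e^{-4-l}\int\chi(u)dm_\varphi$. Since
$\varphi^1\le\max(\varphi,\rho)\le0$ on $B$, \eqref{eq:Enorm} gives
$\cE(\varphi^1)\le0$. This proves \eqref{eq:energy}.

Now take $\rho=\rho_1$ and $\epsilon=1/(10e^5)$. We claim that
\begin{equation}\label{eq:int}
 \int e^{-(1-\epsilon)\varphi-\epsilon\rho_1}dx\le C .
\end{equation}
Write $x=e^{s/2}z$ with $z\in S^7$, so that $dx=ce^{4s}ds\,d\sigma$, and
put $\ell=-\log|q(z)|$. The definition of $\varphi_4$ and \eqref{eq:growth}
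give
\[
 \varphi(x)-4s\ge\varphi_4(z),\qquad
 \rho_1(x)-4s\ge-3\ell+|s-\ell|-C .
\]
So the integral is at most
$C\int e^{-(1-\epsilon)\varphi_4}|q|^{-3\epsilon}d\sigma$. Apply H\"older's
inequality with exponents $(1-\frac78\epsilon)^{-1}$ and $8/(7\epsilon)$.
The first factor is bounded by Lemma~\ref{lem:alpha}. The second is finite
because $|q|^{-24/7}$ is integrable: $q$ vanishes transversally, in real
codimension four. This proves \eqref{eq:int}. Jensen's inequality now gives
\[
 \cM(\varphi)\ge-C-\epsilon\int(\rho_1-\varphi)_+dm_\varphi-\cE(\varphi),
\]
and \eqref{eq:coercive} follows from \eqref{eq:energy}.
\end{proof}

\subsection{Pointwise estimates}
On the compact orbifolds $X_l$ we use Yau's theorem, the uniform
exponential integrability of normalized potentials, and Ko\l odziej's
$L^\infty$ estimate for densities in $L^2$ \cite{EGZ}. In the next two
lemmas $l\le k$, $\rho\in\cH_l$, $\varphi\in\cH_k$ and $u=\rho-\varphi$.
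The constants depend only on $\rho$ and $A$.

\begin{lemma}\label{lem:C0}
Write $m_\varphi=\mathsf F e^{-\rho}dx$. If $\mathsf F\le A(1+e^u)$ and
$\int u_+dm_\varphi\le A$, then $u\le C$.
\end{lemma}
\begin{proof}
The function $\chi(u)\mathsf F$ is smooth on $X_l$. Solve
\[
 \omega_{\rho+\psi}^4=c\,(1+\chi(u)\mathsf F)e^{-\rho}dx,\qquad
 \sup\psi=0 .
\]
The solution is invariant by uniqueness, and $C^{-1}\le c\le C$. For
$0<\delta\le1$ the function $u+\delta\psi$ attains its maximum, on $X$ if
$l<k$ and on $X_k$ if $l=k$. At that point
$\omega_\varphi\ge\delta\omega_{\rho+\psi}$ and
$\mu_\varphi=\mu_{\rho+\delta\psi}\le4+l$. So
$\mathsf F\ge C^{-1}\delta^4\chi(u)\mathsf F$ there, and therefore
\[
 u\le-\delta\psi+C\delta^{-4}\qquad\text{everywhere}.
\]
For a small fixed $\delta$, exponential integrability of $\psi$ gives
$\int e^{3u}e^{-\rho}dx\le C$. Hence $\chi(u)\mathsf F$ is bounded in
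$L^2$, and Ko\l odziej's estimate bounds $\psi$. The displayed inequality
now bounds $u$.
\end{proof}

\begin{lemma}\label{lem:C2}
If $u\le A$ and $\Ric(\omega_\varphi)+\beta\ddc\mu_\varphi\ge0$ for some
$\beta\in[0,1]$, then
$\tr_{\omega_\varphi}\omega_\rho\le Ce^{-\Lambda u}$.
\end{lemma}
\begin{proof}
Put $e=\tr_{\omega_\varphi}\omega_\rho$ and
$L=\Delta_{\omega_\varphi}-\beta\xi$. We have
$\xi e=\tr_{\omega_\varphi}\ddc\mu_\rho
-\langle\ddc\mu_\varphi,\omega_\rho\rangle$. The Chern--Lu inequality and
the hypothesis therefore give $L\log e\ge-C_1e-C$. Also
\[
 Lu=e-4-\beta(\mu_\rho-\mu_\varphi)\ge e-C .
\]
With $\Lambda=\max(C_1+1,l+2)$ we obtain $L(\log e+\Lambda u)\ge e-C$.

If $l<k$, the coordinate normal to the divisor at infinity of $X_k$ has
size $|y|^{-k/2}$, so $e=O(|y|^k)$. Since $\Lambda(k-l)>k$, the function
$\log e+\Lambda u$ tends to $-\infty$ at infinity. So in all cases it
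attains its maximum. There $e\le C$, and the lemma follows.
\end{proof}

Once the potential and the volume form are bounded, Lemma~\ref{lem:C2}
bounds the metric on both sides. Then $\mu_\varphi$ is H\"older continuous,
and the $C^{2,\alpha}$ estimate \cite{TWWY} and Schauder theory bound all
derivatives for the equations below.

\section{Proof of Theorem 1.2}\label{sec:example}

\subsection{Solitons on the orbifolds}

\begin{proposition}\label{prop:orb}
For all large $k$ there is a normalized $\varphi_k\in\cH_k$ with
$m_{\varphi_k}=e^{c_k-\varphi_k}dx$ and $\cM(\varphi_k)\le C$, where $C$ is
independent of $k$.
\end{proposition}
\begin{proof}
By \eqref{eq:Enorm}, choose $\rho\in\cH_k$ with $\rho\le0$ on $B$ and
$\cE(\rho)\ge-1$. Add a constant so that $\int e^{-\rho}dx=1$. This
constant is at least $\log\operatorname{vol}B$, so $\cE(\rho)\ge-C$
uniformly in $k$. Consider
\begin{equation}\label{eq:path}
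 m_{\varphi}=e^{-t\varphi-(1-t)\rho}dx,\qquad0\le t\le1 .
\end{equation}

To solve it for $t=0$, deform $\beta$ from $0$ to $b_k$ in
$e^{-\beta\mu_\varphi}\omega_\varphi^4=ce^{-\rho}dx$, starting from Yau's
theorem. The linearization is invertible modulo constants. Closedness
follows from $0\le\mu_\varphi\le4+k$, Ko\l odziej's estimate and
Lemma~\ref{lem:C2}. For small $t$, solve
$m_\varphi=e^{c(t)-t(\varphi-\rho)}e^{-\rho}dx$ by the implicit function
theorem. Since $c(0)=0$, subtracting $c(t)/t$ gives a smooth family
$\varphi_t$ of solutions of \eqref{eq:path}. For $0<t<1$ we have
$\Ric(\omega_\varphi)+b_k\ddc\mu_\varphi>t\omega_\varphi$. The Bochner
formula then shows that $\Delta-b_k\xi+t$ is invertible on invariant
functions. So the family continues on a maximal interval $[0,t_*)$, with
$t_*\le1$.

Put $I=\cE(\varphi_t)-\cE(\rho)$ and
$J=\int(\varphi_t-\rho)dm_{\varphi_t}$. Differentiating the total mass in
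\eqref{eq:path} gives $tI'=-J$, and concavity gives $J\le I$. Hence
$(tI)'\ge0$ and $I\ge0$. Therefore
\begin{equation}\label{eq:Mbound}
 \cM(\varphi_t)=(1-t)J-\cE(\varphi_t)\le-tI-\cE(\rho)\le C ,
\end{equation}
uniformly in $k$.

In the rest of the proof constants may depend on $k$. Let
$\psi_t=T_{s(t)}\varphi_t+\text{const}$ be normalized.
Proposition~\ref{prop:coercive} and \eqref{eq:Mbound} bound $\cE(\psi_t)$
and $\int(\rho-\psi_t)_+dm_{\psi_t}$. They therefore bound the entropy of
$m_{\psi_t}$ relative to $e^{-\rho}dx$, so these measures are uniformly
integrable. The divergence theorem, applied to the right side of
\eqref{eq:path}, gives
$\int(t\mu_{\varphi_t}+(1-t)\mu_\rho-4)dm_{\varphi_t}=0$. As $t<1$ and
$\mu_{\varphi_t}$ has mean $4$, this says
\[
 \int\mu_\rho(e^{s(t)/2}x)\,dm_{\psi_t}(x)=4 .
\]
The integrand tends almost everywhere to $4+k$ as $s\to+\infty$, and to $0$
as $s\to-\infty$. Hence $s(t)$ is bounded.

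Now $m_{\psi_t}=e^{c-t\psi_t-(1-t)T_{s(t)}\rho}dx$, and $c\le C$ because
$\psi_t\le0$ on $B$. Lemma~\ref{lem:C0} with $l=k$ gives
$\psi_t\ge\rho-C$, and $\psi_t\le\rho+C$ by normalization.
Lemma~\ref{lem:C2} then gives bounds in $C^\infty$. So $t_*=1$, and a
subsequential limit of $\psi_t$, normalized again if necessary, is the
required solution.
\end{proof}

\subsection{The complete limit}
We have $\cM(\varphi_k)=c_k-\cE(\varphi_k)$. So \eqref{eq:coercive} and
Proposition~\ref{prop:orb} bound $\cE(\varphi_k)$ and $c_k$. By
\eqref{eq:energy} and Lemma~\ref{lem:C0},
\begin{equation}\label{eq:lower}
 \varphi_k\ge\rho_l-C_l\qquad(k\ge l).
\end{equation}
Write $\mu_k=\mu_{\varphi_k}$. Applying $\xi$ to the equation gives
$\Delta\mu_k-b_k|\partial\mu_k|^2=4-\mu_k$. The scalar curvature
$R=4-b_k\Delta\mu_k$ of the compact soliton is nonnegative by the maximum
principle. Hence
\begin{equation}\label{eq:grad}
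 \xi\mu_k=|\partial\mu_k|^2\le C(\mu_k+1).
\end{equation}

On $B$ the functions $\varphi_k$ are uniformly bounded. By convexity along
orbits, so are the $\mu_k$ on $e^{-1/2}B$. Integrating \eqref{eq:grad}
bounds $\mu_k$, and then $\varphi_k$, on each compact subset of $\C^4$. The
functions $\varphi_k-\rho_1$ are $\omega_{\rho_1}$-plurisubharmonic on $X$.
The maximum principle on discs transverse to $\{w=0\}$ bounds them above
near this divisor too. So they are locally uniformly bounded on $X$. Since
$\mu_k$ increases along orbits, it is locally uniformly bounded as well.
Lemma~\ref{lem:C2} with $l=1$ now gives local $C^\infty$ bounds. A
subsequence converges to a K\"ahler metric $\omega=\ddc\varphi$ on $X$ that
satisfies \eqref{eq:shrinker} with $f=b\mu_\varphi+\text{const}$.

Let $x\in X$ have $|y|=e^s>1$. Average $\mu_\varphi$ along the orbit from
$\{|y|=1\}$ to $x$. Monotonicity and \eqref{eq:lower} give
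$\mu_\varphi(x)\ge4+l-o(1)$ as $s\to\infty$, for every $l$. So
$\mu_\varphi$ is proper. By \eqref{eq:grad}, $\sqrt{\mu_\varphi+1}$ is
Lipschitz. Hence $\omega$ is complete, and $(X,\omega,f)$ is a shrinker.

\subsection{The curvature is unbounded}
We need Kodaira's stability theorem \cite{Kod} for a smoothly convergent
sequence of complex structures, and include a proof.

\begin{lemma}\label{lem:kodaira}
Let $z$ be a proper holomorphic submersion from $(U,J)$ to a ball in
$\C^r$, and let $S=z^{-1}(0)$ be connected with $H^1(S,\mathcal O)=0$. If
complex structures $J_j$ converge smoothly to $J$, there are $J_j$-complex
submanifolds $S_j$ converging smoothly to $S$.
\end{lemma}
\begin{proof}
Trivialize $z$ smoothly. Let $\varsigma_j$ be the $(1,0)$-part of $dz$ for
$J_j$. Choose convergent subbundles $H_j\subset\Lambda^{1,0}_{J_j}$
complementary to the components of $\varsigma_j$. For small
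$u\in C^{2,\alpha}(S,\C^r)$, the restriction of $H_j$ to the graph of $u$
defines an almost complex structure $I$ on $S$, $C^1$-close to $J|_S$. Let
$\eta$ be the $(0,1)$-part, for $I$, of $\varsigma_j$ restricted to the
graph. The graph is $J_j$-complex exactly when $\eta=0$.

By integrability, $d\varsigma_j$ and the differentials of sections of $H_j$
lie in the ideal generated by $\varsigma_j$ and $H_j$. Both $d\varsigma_j$
and the restriction of $\varsigma_j$ to the graph are small. Taking
$(0,2)$-parts for $I$ therefore gives $|(d\eta)^{0,2}|\le\eps|\eta|$, where
$\eps\to0$ as $j\to\infty$ and $u\to0$. Let $\eta'$ be the $(0,1)$-part of
$\eta$ for $J$. Then $|\eta|\le2|\eta'|$ and
$|\bar\partial\eta'|\le C\eps(|\eta'|+|\nabla\eta'|)$, after enlarging
$\eps$.

For $J_j=J$, the derivative of $\eta'$ at $u=0$ is $\bar\partial u$. The
implicit function theorem, on functions of mean zero, gives $u_j\to0$ with
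$\bar\partial^*\eta'=0$. Since $H^{0,1}(S)=0$, we have
$\|\eta'\|_{W^{1,2}}\le C\|\bar\partial\eta'\|_{L^2}$, which forces
$\eta'=0$. Elliptic regularity gives smooth convergence.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:example}]
The fibre $F_y$ is an intersection of two quadrics, with discriminant
\begin{equation}\label{eq:disc}
 \det(\lambda q_1+\nu q_2)\cdot(\lambda y_1+\nu y_2).
\end{equation}
The critical set of $q$ consists of four lines, on which $q$ is finite. So
every fibre has isolated singularities and is an irreducible surface. Fix
$y_*\ne0$ for which \eqref{eq:disc} has a double root, and a point
$x_*\in F_{y_*}$.

Suppose the curvature is bounded. Then $\wh(t)$ is a noncollapsed Type I
flow. Its blow-ups at $x_*$ subconverge smoothly to a complete shrinking
soliton \cite{Naber}, \cite[Theorem~1.4]{EMT}. Thus, for some
$\sigma_j\to0$ and $x_j=\delta_{\sigma_j}^{-1}x_*$, the manifolds
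$(X,\omega,x_j)$ converge smoothly, with their complex structures, to a
shrinker $Z$.

The fibres $F_y$ are connected and have equal volume. By bounded geometry
and the monotonicity formula they have uniformly bounded diameter. Bishop's
theorem, applied in convergent holomorphic charts, shows that a compact
analytic surface passes through every point of $Z$. So the general fibre
$S$ of the Fano fibration of $Z$ given by \cite{SZ} is a Fano manifold of
dimension at least two. Lemma~\ref{lem:kodaira} gives compact connected
submanifolds $S_j\subset X$, at bounded distance from $x_j$, that converge
smoothly to $S$. Each lies in a fibre of $\pi$. Hence $\dim S=2$ and
$S_j=F_{y_j}$, and $S$ is a smooth quartic del Pezzo surface.

By Lemma~\ref{lem:basic}(i), $f$ is comparable to $|y|^{1/b}$ at infinity,
and $\sqrt f$ is Lipschitz. So the maps $y/|y(x_j)|$ subconverge to a
bounded holomorphic map on $Z$. It is constant, because $Z$ is
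quasi-projective. Therefore $[y_j]\to[y_*]$ in $\PP^1$. Thus one root of
\eqref{eq:disc} for $F_{y_j}$ approaches one of the four fixed roots, and
some cross-ratio of the five roots degenerates.

On the other hand, $h^0(-K_{S_j})=h^0(-K_S)=5$, so the anticanonical
embeddings of $S_j$ converge, in suitable bases, to that of $S$. Their
pencils of quadrics then converge to the pencil of $S$, whose discriminant
has five distinct roots. This is a contradiction.
\end{proof}

\end{document}
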